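# Vectorial Allen–Cahn systems: integral Brakke flows at critical coupling, and rectifiability in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Laux and Takasao proved that an Allen–Cahn system whose coupling vanishes like $\varepsilon^{1-\alpha}$, $0<\alpha<1$, converges to a rectifiable Brakke flow if the initial data are well prepared. We prove convergence for all $0<\alpha\le1$. At $\alpha=1$ the potential is a fixed $n$-well polynomial. We show that the limit is an integral Brakke flow and that it transports the phases, and we allow arbitrary $[0,1]^n$-valued data of bounded energy. The proof rests on a structure theorem for arbitrary nondegenerate multi-well potentials in every dimension, which was previously known only in dimension two.

## 1. Introduction

Let $d\ge2$. We study solutions $u:\mathbb T^d\times[0,\infty)\to\mathbb R^n$ of
$$\partial_tu=\Delta u-\varepsilon^{-2}\nabla V(u).\tag{1.1}$$
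The energy density and the discrepancy are
$$e=\tfrac\varepsilon2|\nabla u|^2+\tfrac1\varepsilon V(u),\qquad \xi=\tfrac\varepsilon2|\nabla u|^2-\tfrac1\varepsilon V(u).$$

A family of Radon measures $(\omega_t)_{t\ge0}$ is a *rectifiable Brakke flow* if two conditions hold. First, for a.e. $t$, $\omega_t=\theta_t\mathcal H^{d-1}\llcorner\Sigma_t$ is rectifiable and has a normal generalized mean curvature $H$, with $H\in L^2(d\omega_t\,dt)$. Second,
$$\int\varphi\,d\omega_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\varphi|H|^2+H\cdot\nabla\varphi+\partial_t\varphi\big)\,d\omega_t\,dt\tag{1.2}$$
for all $0\le t_1<t_2$ and all $0\le\varphi\in C^1$. The flow is *integral* if $\theta_t$ is integer-valued for a.e. $t$.

### Previous results

In the scalar case, Ilmanen [I] proved convergence to a Brakke flow and asked for an extension to systems. Tonegawa [T] proved integrality. For systems, convergence is known if the energies are assumed to converge [LS, St], and for special potentials as long as a strong solution exists [FM]. The best unconditional results are the following.

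**Weak coupling.** Let $n\ge2$, $W(s)=s^2(1-s)^2$, $\phi(s)=\sqrt2(s^2/2-s^3/3)$, $\sigma=\phi(1)$, and
$$V^\Lambda(u)=\sum_{i=1}^nW(u_i)+\frac\Lambda2\Big(\sigma-\sum_{i=1}^n\phi(u_i)\Big)^2.\tag{1.3}$$
For $\Lambda>0$ the zeros of $V^\Lambda$ are the $n$ standard basis vectors. Laux and Takasao [LT] prove convergence to a rectifiable Brakke flow when $\Lambda=\varepsilon^{1-\alpha}$ with $0<\alpha<1$. Their data are $[0,1]^n$-valued and have bounded energy. The data must also satisfy a gradient bound, a pointwise discrepancy bound and an upper density bound. Their proof needs $\Lambda\to0$, and they leave integrality open.

**General potentials, $d=2$.** For a potential with finitely many nondegenerate wells, Bethuel [B] proved that the energy of critical points in the plane concentrates on a rectifiable set. He also showed that the discrepancy need not vanish. Dai, Fu, Wang and Wang [DFWW] extended his theorem to (1.1) on $\mathbb T^2$ and derived a localized energy inequality.

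### New results

**Theorem 1.** *Let $d,n\ge2$, $\varepsilon_k\to0$, $0<\Lambda_k\le1$ and $\Lambda_k/\varepsilon_k\to\infty$. Let $u_k$ solve (1.1) with $\varepsilon=\varepsilon_k$ and $V=V^{\Lambda_k}$, with initial data in $H^1(\mathbb T^d;[0,1]^n)$ of uniformly bounded energy.*

*Then along a subsequence $e_k(\cdot,t)\,dx\rightharpoonup2\sigma\mu_t$ for every $t\ge0$, and $u_k\to(\chi_1,\dots,\chi_n)$ in $C_{\rm loc}([0,\infty);L^1)$, where the $\chi_i$ are the indicator functions of a partition. For every such subsequence:*

1. *$(\mu_t)_{t\ge0}$ is an integral Brakke flow.*
2. *$\frac12\sum_i|\nabla\chi_i(\cdot,t)|\le\mu_t$ for all $t$, and $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ as measures on $\mathbb T^d\times(0,\infty)$.*
3. *$\xi_k\to0$ in $L^1(\mathbb T^d\times(0,t_*))$ for every $t_*<\infty$.*

This improves the main theorem of [LT] in four ways.

- It includes $\Lambda\equiv1$, that is, $\alpha=1$. To my knowledge this is the first unconditional convergence theorem to multiphase Brakke flow for a coupled potential independent of $\varepsilon$.
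- It proves integrality, with the correct surface tension $2\sigma$.
- It removes the gradient, discrepancy and density assumptions on the data.
- It shows that the phases move with velocity $H$, as in the flows of Stuvard and Tonegawa [ST].

The last three points are new also for $\alpha<1$. I do not claim unit density, and I do not treat $\Lambda>1$ in Theorem 1.

The second theorem concerns general potentials. Let $\mathcal K\subset\mathbb R^n$ be compact, and let $V_k$ be smooth, with derivatives of every order bounded near $\mathcal K$ uniformly in $k$. Call $(V_k,\varepsilon_k)$ *admissible* if $\varepsilon_k\to0$ and there are finite sets $\emptyset\ne Z_0\subset Z\subset\mathcal K$ and constants $c_0,\delta_0>0$ such that the balls $\bar B_{2\delta_0}(p)$, $p\in Z$, are disjoint and the following hold on $\mathcal K$:

- **(A1)** $c_0\operatorname{dist}(u,Z)^2\le V_k(u)\le c_0^{-1}\operatorname{dist}(u,Z_0)^2$.
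- **(A2)** $(u-p)\cdot\nabla V_k(u)\ge c_0|u-p|^2$ if $p\in Z$ and $|u-p|\le2\delta_0$.
- **(A3)** $V_k/\varepsilon_k\to\infty$ uniformly on compact subsets of $\mathcal K\setminus Z_0$.

Every fixed smooth $V\ge0$ with finitely many zeros, all nondegenerate, is admissible. One takes $Z=Z_0=V^{-1}(0)$ and any compact $\mathcal K\supset Z$. If $u\cdot\nabla V(u)\ge0$ for large $|u|$, solutions with uniformly bounded data stay in a fixed ball. The points of $Z\setminus Z_0$ allow for the false wells of (1.3) when $\Lambda_k\to0$.

**Theorem 2.** *Let $d\ge2$, let $(V_k,\varepsilon_k)$ be admissible, and let $u_k$ be $\mathcal K$-valued solutions of (1.1) with initial energy at most $E_0$. Along a subsequence, $e_k(\cdot,t)\,dx\rightharpoonup\omega_t$ for all $t\ge0$, and $u_k\to\sum_{p\in Z_0}p\chi_p$ in $C_{\rm loc}([0,\infty);L^1)$ for a partition $(\chi_p)$. Put $\omega=\omega_t\,dt$. There are $c>0$, $H\in L^2(\omega;\mathbb R^d)$ and a symmetric matrix field $Q$ with the following properties.*

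1. *For a.e. $t$, $\omega_t=\theta_t\mathcal H^{d-1}\llcorner\Sigma_t$, where $\Sigma_t$ is rectifiable with unit normal $\nu$, and $\theta_t\ge c$.*
2. *In space-time, $\varepsilon_k\nabla u_k^{\mathsf T}\nabla u_k\rightharpoonup(\nu\otimes\nu+Q)\,\omega$ and $\xi_k\rightharpoonup(\operatorname{tr}Q)\,\omega$. Moreover $Q\ge0$, $Q\nu=0$ and $\operatorname{tr}Q\le1-c$.*
3. *For a.e. $t$, $\operatorname{div}[(I-\nu\otimes\nu-Q)\omega_t]=H\omega_t$. Inequality (1.2) holds for all $0\le t_1<t_2$.*
4. *$\partial_t\chi_p+H\cdot\nabla\chi_p=0$ for all $p\in Z_0$.*
5. *If $\limsup_k\int_0^{t_*}\!\int\xi_k\le0$ for all $t_*$, then $Q=0$ and $(\omega_t)$ is a rectifiable Brakke flow.*

Parts 1–3 extend the rectifiability theorem and the discrepancy relations of [B, DFWW] to all dimensions. By Bethuel's examples, $Q$ cannot be omitted in general.

### Method

No monotonicity formula is used. There are two new ingredients.

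The first is a test vector field for the stress-energy tensor (Lemma 5). It replaces the planar step in Bethuel's strategy, which combines a Pohozaev identity with estimates near the wells. Testing divergence-constrained tensors with Brenier maps is an idea of Serre [Se]. Related recent work on concentration and Michael–Simon inequalities is in [GR, MS].

The second is an integrated Modica inequality for (1.3) (Proposition 8). It says that $\int\xi\le o(1)$. Theorem 2 says that the limit of $\xi$ is nonnegative, so the two together give equipartition.

We use the following rectifiability criterion.

**Theorem R** ([ADHR, Theorem 1.3 and Section 3]). *Let $T$ be a $d\times d$ matrix-valued measure whose divergence is a measure. Suppose that $dT/d|T|$ has rank at least $d-1$ at $|T|$-a.e. point. Then $|T|\ll\mathcal H^{d-1}$, and the restriction of $|T|$ to the set where its upper $(d-1)$-density is positive is concentrated on a $(d-1)$-rectifiable set.*

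## 2. Preliminaries

In Sections 2–4 we work under the hypotheses of Theorem 2 and often drop the index $k$. Constants $c,C$ do not depend on $k$. Put
$$M=\varepsilon\nabla u^{\mathsf T}\nabla u,\quad T=eI-M,\quad J=-\varepsilon\nabla u^{\mathsf T}\partial_tu,\quad \mathcal D(t)=\int\varepsilon|\partial_tu|^2dx.$$
Equation (1.1) gives
$$\operatorname{div}T=J,\qquad\partial_te+\operatorname{div}J=-\varepsilon|\partial_tu|^2.\tag{2.1}$$
Hence $\int e\,dx\le E_0$ and $\int_0^\infty\mathcal D\,dt\le E_0$. We also have $-eI\le T\le eI$ and $|J|^2\le2e\,\varepsilon|\partial_tu|^2$. Interior parabolic estimates in the variables $(x/\varepsilon,t/\varepsilon^2)$ give
$$\varepsilon^{l+2m}|\nabla^l\partial_t^mu|\le C_{l,m}\qquad\text{for }t\ge\varepsilon^2.\tag{2.2}$$
Let $z=\operatorname{dist}(u,Z)$ and $\tilde e=\varepsilon|\nabla u|^2+z^2/\varepsilon$. By (2.2) and (A1), for $t\ge\varepsilon^2$ and $\tau>0$,
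$$\tilde e\le C_\tau V/\varepsilon\qquad\text{on }\{z\ge\tau\}.\tag{2.3}$$

**Lemma 3.** *For $t\ge\varepsilon^2$, $0<\tau\le\delta_0$ and $0\le\varphi\in C^1(\mathbb T^d)$,*
$$\int_{\{z<\tau\}}\varphi\tilde e\le C_1\tau\int_{\{z\ge\delta_0\}}\varphi\frac V\varepsilon+\mathrm{err},\qquad\int\varphi\operatorname{tr}M\le(2-c)\int\varphi e+\mathrm{err},$$
*where $\mathrm{err}=C\|\varphi\|_{C^1}\sqrt{\varepsilon(E_0+\mathcal D(t))}$. The constants do not depend on $\tau$.*

*Proof.* Let $\pi_\tau$ be the nearest-point projection onto $\bar B_\tau(0)\subset\mathbb R^n$. Let $\psi_p\in C_c^\infty(B_{2\delta_0}(p);[0,1])$ equal $1$ on $B_{\delta_0}(p)$. Put $\Xi(u)=\sum_{p\in Z}\psi_p(u)\pi_\tau(u-p)$. Testing (1.1) with $\varepsilon\varphi\,\Xi(u)$ gives
$$\int\varphi\Big(\varepsilon\nabla u:\nabla[\Xi(u)]+\tfrac1\varepsilon\Xi(u)\cdot\nabla V(u)\Big)\le\mathrm{err}.$$
By (A2), the bracket is at least $c\tilde e$ on $\{z<\tau\}$. Elsewhere, (A2) and the monotonicity of $\pi_\tau$ show that only the term containing $\nabla\psi_p$ can be negative. That term is at least $-C\tau\varepsilon|\nabla u|^2\mathbf 1_{\{z\ge\delta_0\}}$. With (2.3), this proves the first inequality.

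Taking $\tau=\delta_0$ and using (2.3) again gives $\int\varphi\operatorname{tr}M\le C\int\varphi V/\varepsilon+\mathrm{err}$. The second inequality follows because $V/\varepsilon=e-\frac12\operatorname{tr}M$. ∎

**Lemma 4.** *Let $m$ be a Radon measure on an open subset of $\mathbb R^l$, and let $F\in L^1_{\rm loc}(m;\mathbb R^l)$ be such that $\operatorname{div}(Fm)$ is a Radon measure. Let $\Sigma$ be $(l-1)$-rectifiable with locally finite measure, and suppose $\mathcal H^{l-1}\llcorner\Sigma\ll m$. Then $F$ is tangent to $\Sigma$ at $\mathcal H^{l-1}$-a.e. point of $\Sigma$.*

*Proof.* Take the Lebesgue decomposition $m=\vartheta\mathcal H^{l-1}\llcorner\Sigma+m_s$. Then $\vartheta>0$ a.e. on $\Sigma$. By differentiation of measures, two facts hold at a.e. $x\in\Sigma$. The blow-ups of $Fm$, normalized by $r^{1-l}$, converge to $\vartheta(x)F(x)\mathcal H^{l-1}\llcorner T_x\Sigma$. Also $|\operatorname{div}(Fm)|(B_r(x))=O(r^{l-1})$.

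The divergences of the blow-ups therefore have local mass $O(r)$. So the limit is divergence-free, which forces $F(x)\in T_x\Sigma$. ∎

## 3. A test vector field

**Lemma 5.** *Let $1\le\ell\le d$, $0<\delta<1$, $\varepsilon>0$ and $x_1,\dots,x_N\in\mathbb R^d$. There is a smooth $X:\mathbb R^d\to\mathbb R^d$ with $\nabla X$ symmetric such that*
$$0\le\nabla X\le I,\qquad|X|\le C_d\,\delta^{-1}\varepsilon N^{1/(d-\ell+1)},\qquad\operatorname{div}X\ge\ell(1-\delta)\ \text{ on }\bigcup_iB_\varepsilon(x_i).$$

*Proof.* By scaling, assume $\varepsilon=1$. Put $L=3N^{1/d}$.

*Step 1: convex potentials.* For $y\in(\mathbb R^d)^N$ let $U_y=\bigcup_iB_3(y_i)$, so that $|U_y|\le|B_L|$. By the theorems of Brenier and McCann [V, Chapters 2 and 4], there is a convex function whose gradient transports Lebesgue measure on $U_y$ to Lebesgue measure on the centred ball of the same volume. Its Alexandrov Hessian has determinant $1$ a.e. in $U_y$. Replacing it by the supremum of its tangent planes over $U_y$, we may take it to be convex and $L$-Lipschitz on $\mathbb R^d$.

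Let $\Psi_y$ be its convolution with a fixed nonnegative mollifier supported in $B_1$. Then
$$|\nabla\Psi_y|\le L,\qquad0\le\nabla^2\Psi_y\le CL\,I.\tag{3.1}$$
The distributional Hessian of a convex function dominates its Alexandrov Hessian. The function $\det^{1/d}$ is monotone and concave on nonnegative matrices. Hence $\det\nabla^2\Psi_y\ge1$ on $\bigcup_iB_2(y_i)$.

*Step 2: continuous dependence on $y$.* Take a locally finite continuous partition of unity $(\vartheta_m)$ on $(\mathbb R^d)^N$ and points $y^m$ with $\max_i|y_i-y_i^m|<1$ on $\operatorname{spt}\vartheta_m$. Put $\Psi^y=\sum_m\vartheta_m(y)\Psi_{y^m}$. This function satisfies (3.1). By concavity, $\det\nabla^2\Psi^y\ge1$ on $\bigcup_iB_1(y_i)$.

On that set, the $\ell$-th largest eigenvalue $\lambda_\ell$ of $\nabla^2\Psi^y$ satisfies $(CL)^{\ell-1}\lambda_\ell^{d-\ell+1}\ge1$. Set
$$b=\delta^{-1}(CL)^{(\ell-1)/(d-\ell+1)}.$$
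Then $b\nabla^2\Psi^y$ has at least $\ell$ eigenvalues $\ge1/\delta$ on $\bigcup_iB_1(y_i)$. Moreover $bL\le C_d\delta^{-1}N^{1/(d-\ell+1)}$.

*Step 3: a fixed point.* The map $P_y=(\mathrm{id}+b\nabla\Psi^y)^{-1}$ is smooth and $1$-Lipschitz. It moves points by at most $bL$ and depends continuously on $y$. By Brouwer's theorem, $y\mapsto(P_y(x_i))_{i}$ has a fixed point $y\in\prod_i\bar B_{bL}(x_i)$.

For this $y$, put $X=\mathrm{id}-P_y$. Then $|X|\le bL$, and
$$\nabla X(x)=I-\big(I+b\nabla^2\Psi^y(P_y(x))\big)^{-1}$$
is symmetric and lies between $0$ and $I$. Since $P_y(x_i)=y_i$, we have $P_y(B_1(x_i))\subset B_1(y_i)$. So on $B_1(x_i)$ at least $\ell$ eigenvalues of $\nabla X$ are $\ge1/(1+\delta)\ge1-\delta$. ∎

## 4. Proof of Theorem 2

**Proposition 6.** *Fix $t>0$ and a subsequence along which $\mathcal D_k(t)$ is bounded and, at time $t$,*
$$e_k\rightharpoonup\omega_t,\qquad M_k\rightharpoonup B\omega_t,\qquad|J_k|\rightharpoonup\bar J.$$
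*Then $\omega_t=\theta\mathcal H^{d-1}\llcorner\Sigma$ with $\Sigma$ rectifiable and $\theta\ge c$. Moreover $B=\nu\otimes\nu+Q$ with $Q\ge0$, $Q\nu=0$ and $\operatorname{tr}Q\le1-c$.*

*Proof.* We first show that, for concentric balls with $r<1/8$,
$$\omega_t(\bar B_r)\le C\,\omega_t(\bar B_{2r})^{\frac1{d-1}}\Big(\bar J(\bar B_{2r})+\frac{\omega_t(\bar B_{2r})}r\Big).\tag{4.1}$$
Take $\varphi\in C_c^\infty(B_{2r};[0,1])$ with $\varphi=1$ on $\bar B_r$ and $|\nabla\varphi|\le2/r$. For any field $X$ from Lemma 5, the bound $\nabla X\le I$ and (2.1) give
$$T:\nabla X\ge e\operatorname{div}X-\varepsilon|\nabla u|^2,\qquad\int\varphi\,T:\nabla X\le\|X\|_\infty\int_{B_{2r}}\Big(|J|+\frac{2e}r\Big).\tag{4.2}$$

We also need a covering bound. For $Y\in\{Z_0,Z\}$ and $s>0$, let
$$K(Y,s)=\{\operatorname{dist}(u,Y)\ge s\}\cap\operatorname{spt}\varphi.$$
Choose a maximal $\varepsilon$-separated subset $x_1,\dots,x_N$ of this set. The balls $B_\varepsilon(x_i)$ cover it. By (2.2), for a small $c_s>0$ and large $k$, the balls $B_{c_s\varepsilon}(x_i)$ are disjoint, lie in $B_{2r}$, and satisfy $\operatorname{dist}(u,Y)\ge s/2$. Thus
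$$N\varepsilon^d\,\inf\{V_k(w)/\varepsilon:\ w\in\mathcal K,\ \operatorname{dist}(w,Y)\ge s/2\}\le C_s\int_{B_{2r}}e.\tag{4.3}$$
If the set is empty, we use $X=0$ below.

*Step 1: false wells.* Let $K=K(Z_0,\delta_0)$. By (A3) and (4.3), $N\varepsilon^d\to0$. Lemma 5 with $\ell=1$ and $\delta=\frac12$ gives fields with $\|X\|_\infty\to0$. By (4.2),
$$\tfrac12\int_K\varphi e\le\int\varphi\,\varepsilon|\nabla u|^2+o(1).$$
On $\operatorname{spt}\varphi\setminus K$ we have $z=\operatorname{dist}(u,Z_0)$, so $e\le C\tilde e$ by (A1). Hence
$$\int\varphi e\le C\int\varphi\tilde e+o(1).\tag{4.4}$$

*Step 2: proof of (4.1).* Now let $\tau=\min\{\delta_0,1/(2C_1)\}$ and $K=K(Z,\tau)$. By Lemma 3,
$$\int_{K^c}\varphi\tilde e\le\tfrac12\int_K\varphi V/\varepsilon+o(1).\tag{4.5}$$
By (A1) and (4.3), $N\varepsilon^{d-1}\le C\int_{B_{2r}}e$. Apply Lemma 5 with $\ell=2$ and $\delta=1/(2+C_\tau)$, where $C_\tau$ is from (2.3). Then
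$$\|X\|_\infty\le C\Big(\int_{B_{2r}}e\Big)^{1/(d-1)}.$$
On $K$ we have
$$T:\nabla X\ge(2-2\delta)V/\varepsilon-\delta\varepsilon|\nabla u|^2\ge V/\varepsilon.$$
Off $K$ we have $T:\nabla X\ge-\tilde e$. Using (4.5), (2.3) and (4.4), we obtain
$$\int\varphi\,T:\nabla X\ge\tfrac12\int_K\varphi V/\varepsilon-o(1)\ge c\int\varphi e-o(1).$$
Together with (4.2), this gives (4.1) as $k\to\infty$.

*Step 3: density.* At $\omega_t$-a.e. point, the ratio $\bar J(\bar B_r)/\omega_t(\bar B_r)$ stays bounded as $r\to0$, and $\liminf r^{-d}\omega_t(\bar B_r)>0$. The second fact yields radii $r\to0$ with $\omega_t(\bar B_{2r})\le2^{d+1}\omega_t(\bar B_r)$. Along these radii, (4.1) gives $\omega_t(\bar B_{2r})\ge cr^{d-1}$. So the upper $(d-1)$-density of $\omega_t$ is at least $c$ at $\omega_t$-a.e. point.

*Step 4: rectifiability.* We have $B\ge0$, and $\operatorname{tr}B\le2-c$ by Lemma 3. So at most one eigenvalue of $B$ exceeds $1-c/2$. Therefore $I-B$ has rank at least $d-1$, and its norm is bounded above and below. By (2.1), the divergence of $(I-B)\omega_t$ is a measure. Theorem R and Step 3 give $\omega_t=\theta\mathcal H^{d-1}\llcorner\Sigma$ with $\Sigma$ rectifiable and $\theta\ge c$.

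Lemma 4, applied to the rows of $I-B$, gives $B\nu=\nu$. Thus $Q=B-\nu\otimes\nu$ has the stated properties. ∎

*Proof of Theorem 2.* By (2.1), for $\varphi\in C^1(\mathbb T^d)$ the functions $t\mapsto\int\varphi e_k$ have locally bounded variation, uniformly in $k$. Helly's theorem and a diagonal argument give $e_k(\cdot,t)\rightharpoonup\omega_t$ for every $t\ge0$.

Passing to a further subsequence, $M_k\rightharpoonup B\omega$ and $J_k\rightharpoonup H\omega$ in space-time, with $B\ge0$ and $H\in L^2(\omega)$. This follows from $0\le M\le2eI$ and $|J|^2\le2e\,\varepsilon|\partial_tu|^2$. The same bounds exclude concentration on time slices.

*Parts 1 and 2.* By Fatou's lemma, $\liminf_k\mathcal D_k(t)<\infty$ for a.e. $t$. Proposition 6 then gives part 1. Passing to the limit in (2.1) gives $\operatorname{div}[(I-B)\omega_t]=H\omega_t$ for a.e. $t$. Hence $B\nu=\nu$ by Lemma 4. Integrating Lemma 3 in time gives $\operatorname{tr}B\le2-c$.

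In particular $\nu\otimes\nu$ is a spectral projection of $B$, so it is jointly measurable. Put $Q=B-\nu\otimes\nu$. Since $\xi=\operatorname{tr}M-e$, part 2 follows.

*Part 3.* It remains to prove (1.2). For continuous $X$ we have $\varepsilon|\partial_tu|^2\ge2J\cdot X-MX\cdot X$. Therefore, for $\varphi\ge0$,
$$\liminf_k\int_{t_1}^{t_2}\!\!\int\varphi\,\varepsilon|\partial_tu|^2\ge\int_{t_1}^{t_2}\!\!\int\varphi\,(2H\cdot X-BX\cdot X)\,d\omega.\tag{4.6}$$
By density this holds for all $X\in L^2(\omega)$. Part 2 gives $B\le I$, so for $X=H$ the right side is at least $\iint\varphi|H|^2d\omega$. Testing the second identity in (2.1) with $\varphi$ and letting $k\to\infty$ proves (1.2).

*The phases and part 4.* Let $\psi_p$ be as in Lemma 3. By (A1), $|\nabla\psi_p|\le C\sqrt{V_k}$ on $\mathcal K$. Hence
$$|\nabla[\psi_p(u)]|\le Ce,\qquad|\partial_t[\psi_p(u)]|\le C\sqrt{e\,\varepsilon|\partial_tu|^2}.$$
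So $\psi_p(u_k)$ is bounded in $L^\infty_tBV_x\cap C^{1/2}_tL^1_x$. A subsequence converges in $C_{\rm loc}([0,\infty);L^1)$ to some $\chi_p$. By (A3), $\operatorname{dist}(u_k,Z_0)\to0$ in $L^1$, uniformly in $t$. Thus $(\chi_p)_{p\in Z_0}$ is a partition and $u_k\to\sum p\chi_p$.

The same two bounds show that $\chi_p$ is locally $BV$ in space-time and that $|D_{x,t}\chi_p|\ll\omega$. By (2.1), the space-time divergence of $(H,1)\omega$ is a measure. By Lemma 4, $(H,1)$ is tangent to the space-time reduced boundary of $\{\chi_p=1\}$. This is part 4. The tangency argument follows [MR, ST].

*Part 5.* The hypothesis and part 2 give $Q=0$. By part 3, $H$ is then the generalized mean curvature of $\omega_t$. Taking for $X$ in (4.6) arbitrarily large multiples of the tangential part of $H$ shows that $H$ is normal. ∎

**Remark (critical points).** For time-independent solutions, $\bar J=0$. Then (4.1) reads $\Theta(r)\le C\Theta(2r)^{d/(d-1)}$, where $\Theta(r)=r^{1-d}\omega_0(\bar B_r)$. If $\Theta(r)$ is small at $x$, iteration gives density zero at every point of $B_{r/4}(x)$. By Step 3, $\omega_0(B_{r/4}(x))=0$. So $\omega_0(\bar B_r(x))\ge cr^{d-1}$ for all $x\in\operatorname{spt}\omega_0$ and $r<1/8$. Hence $\Sigma$ may be taken closed, as in [B].

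## 5. An integrated Modica inequality

We now specialize to (1.3). Put $v_i=2u_i-1$, replace $\sqrt2\varepsilon$ by $\varepsilon$, and multiply the energy by $4\sqrt2$. Then $v$ solves (1.1) with
$$V(v)=\frac12\sum_i(1-v_i^2)^2+\frac\lambda2g^2,\qquad g=\frac43-\sum_i\Phi(v_i),\qquad\Phi(s)=\int_{-1}^s(1-w^2)\,dw,$$
where $\lambda=\Lambda/4\le\frac14$. The constant $2\sigma$ becomes $\frac83$. We keep this normalization from now on, and $E_0$ denotes the normalized energy bound.

By the maximum principle, $v$ takes values in $\mathcal K=[-1,1]^n$. By the strong maximum principle, each $v_i$ is either identically $\pm1$ or satisfies $|v_i|<1$ for $t>0$.

### 5.1 One-variable weights

For $r\in\mathbb R$ write $v=\tanh r$ and $q=\operatorname{sech}r$. Define
$$\rho=q^4,\qquad a(r)=\int_r^\infty2s\rho(s)\,ds,\qquad\beta=\tfrac12a'+2va.$$
The function $a$ is even and positive, and $a+|a'|\le C(1+|r|)\rho$. Since $\rho'=-4v\rho$,
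$$\tfrac12a''+2va'=-\rho.\tag{5.1}$$
For $j\ge2$, let $G_j(r)=je^{-2j|r|}$, which is the Green function of $1-\partial_r^2/(4j^2)$. Put $\rho_j=G_j*\rho$.

**Lemma 7.** *We have*
$$a=\sum_{j\ge2}j^{-2}\rho_j,\qquad0<\rho_j\le q^3,\qquad|\rho_j'+2v\rho_j|\le2q^3,\qquad|\beta|\le\rho/4.$$

*Proof.* We use $\widehat{q^2}(\zeta)=\pi\zeta/\sinh(\pi\zeta/2)$ and $(q^2)''=4q^2-6q^4$. With Euler's product for $\sinh$, these give
$$\hat\rho(\zeta)=\frac{\pi\zeta(4+\zeta^2)}{6\sinh(\pi\zeta/2)}=\frac43\prod_{j\ge2}\Big(1+\frac{\zeta^2}{4j^2}\Big)^{-1}.$$
From $a'=-2r\rho$ we get
$$\hat a=-2\hat\rho'/\zeta=\hat\rho\sum_{j\ge2}\frac4{4j^2+\zeta^2}.$$
This is the first claim.

Next, $(q^3)''=9q^3-12q^5$, so
$$\Big(1-\frac{\partial_r^2}{4j^2}\Big)q^3=q^3\Big(1-\frac{9-12q^2}{4j^2}\Big)\ge q^4.$$
The last inequality is affine in $j^{-2}\in[0,\frac14]$. At the endpoints it reads $1\ge q$ and $\frac7{16}+\frac34q^2\ge q$, and both are true. Convolving with $G_j$ gives $\rho_j\le q^3$.

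The function $\rho_j$ is even and nonincreasing on $r\ge0$, as a convolution of two such functions. On the other hand,
$$\frac{\rho_j(r)}{\rho(r)}=\int G_j(s)(\cosh s+v\sinh s)^{-4}ds$$
is an even convex function of $v$. So it is nondecreasing for $r\ge0$. Thus $-4v\rho_j\le\rho_j'\le0$ for $r\ge0$, which gives the third claim.

It also follows that $\beta=\frac12\rho\,(a/\rho)'\ge0$ for $r\ge0$. For $r>0$, the bound $\beta\le\rho/4$ is equivalent to
$$\tfrac18\rho\,(4r+1)\coth r-a\ge0.$$
The left side vanishes at infinity, and its derivative is
$$\frac{\rho}{8\sinh^2r}\big(2(1-e^{-2r})-4r-1\big)<0.$$
Since $\beta$ is odd, the last claim follows. ∎

### 5.2 The inequality

Put
$$h=\sum_i\Big|\varepsilon|\nabla v_i|^2-\frac{(1-v_i^2)^2}\varepsilon\Big|+\frac{\lambda g^2}\varepsilon.$$
Note that $2|\xi|\le h$.

**Proposition 8.** *For $0<\lambda\le\frac14$ and $t\ge2\varepsilon^2$,*
$$2\int\xi\,dx+\frac1{40E_0}\Big(\int h\,dx\Big)^2\le C(d,n)\sqrt{\varepsilon\mathcal D(t)}.$$

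*Proof.* In this proof, derivatives are taken in the stretched variables $(x/\varepsilon,t/\varepsilon^2)$. Integrals without a displayed measure, and $L^2$ norms, are taken over the torus with respect to $\varepsilon^{-1}dx$. Let $f$ be the stretched time derivative of $v$. Then
$$f_i=\Delta v_i+(1-v_i^2)(2v_i+\lambda g),\qquad\int|f|\le\sqrt{\varepsilon\mathcal D(t)}.\tag{5.2}$$

Components that are identically $\pm1$ only add a constant to $g$. We omit them from all sums involving the following quantities. For the other components, write $v_i=\tanh r_i$ as in [I], and set
$$q_i=\operatorname{sech}r_i,\quad y_i=|\nabla r_i|^2-1,\quad\eta_i=q_i^2y_i,\quad s_i=\Delta r_i-2v_iy_i,\quad\gamma=\sqrt\lambda\,|g|.$$
Then
$$s_i=-\lambda g+f_i/q_i^2,\qquad2\int\xi\,dx=\int\Big(\sum_i\rho(r_i)y_i-\gamma^2\Big).\tag{5.3}$$

The nonnegative functions $1\pm v_i$ have bounded second derivatives in space and time, by (2.2). Taylor's formula therefore gives $|\nabla v_i|^2+f_i^2\le C(1-|v_i|)\le Cq_i^2$. In particular,
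$$|\eta|+\gamma+(1+|r_i|)^2|f_i|\le C.\tag{5.4}$$

*Step 1: a weighted Bochner identity.* Put $A_j=G_j*(\Phi\circ\tanh)$ and $A=\sum_{j\ge2}j^{-2}A_j$. Then $A_j'=\rho_j$ and $A'=a$, and the series converges in $C^2$.

Fix a component and drop its index. Multiply $\frac12\Delta y=|\nabla^2r|^2+\nabla r\cdot\nabla\Delta r$ by $a(r)$ and integrate by parts. Using $\Delta r=s+2vy$, we get
$$\int a|\nabla^2r|^2=\int s\,\Delta[A(r)]+\int y\Big(\tfrac12\Delta[a(r)]+2v\,\Delta[A(r)]\Big).$$
By (5.1), the last bracket equals $-\rho(1+y)+\beta(s+2vy)$. Therefore
$$\int\Big(\rho y+(\rho-2v\beta)y^2+a|\nabla^2r|^2\Big)=\int s\,\big(\Delta[A(r)]+\beta y\big).$$
By Lemma 7, $(\rho-2v\beta)y^2\ge\frac12\eta^2$.

Insert $s=-\lambda g+f/q^2$ on the right. Since $\Delta[A(r)]=a'(1+y)+a(s+2vy)$, the bound (5.4) gives
$$\frac{|f|}{q^2}\big|\Delta[A(r)]+\beta y\big|\le C(1+|r|)|f|\,(q^2+|\eta|+|f|)\le\frac{\eta^2}{100}+C|f|.$$
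Summing over the components, we obtain
$$\int\Big(\sum_i\rho(r_i)y_i+0.49|\eta|^2\Big)\le-\lambda\int g\,\Delta\sum_iA(r_i)+\frac\lambda4\int|g|\sum_iq_i^2|\eta_i|+C\int|f|.\tag{5.5}$$

*Step 2: the coupling term.* Let $U_j=\sum_iA_j(r_i)$. We have $4j^2A_j-A_j''=4j^2\,\Phi\circ\tanh$. The chain rule then gives
$$(4j^2-\Delta)U_j=\text{const}-4j^2g-F_j,$$
where
$$F_j=\sum_i\Big[\big(\rho_j'(r_i)+2v_i\rho_j(r_i)\big)y_i+\rho_j(r_i)s_i\Big].$$
The operator $L_j=-\Delta(4j^2-\Delta)^{-1}$ is self-adjoint, annihilates constants, and satisfies $0\le L_j^2\le L_j$. Since $-\Delta U_j=-L_j(4j^2g+F_j)$,
$$-\int g\,\Delta U_j\le-4j^2\|L_jg\|^2+\|F_j\|\,\|L_jg\|\le\frac{\|F_j\|^2}{16j^2}.\tag{5.6}$$

Put $m_i=1-|v_i|$ and $\kappa=\lambda\sum_im_i$. Then $q_i^2\le2m_i$. Also $q_i^4\le q_i^3\le\frac43m_i$, because $(1+|v|)\sqrt{1-v^2}\le3\sqrt3/4<\frac43$. Lemma 7, (5.3) and the Cauchy–Schwarz inequality give
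$$\sqrt\lambda\,|F_j|\le\sqrt{8\kappa}\,|\eta|+\tfrac43\kappa\gamma+C|f|,\qquad\frac\lambda4|g|\sum_iq_i^2|\eta_i|\le\sqrt{\kappa/12}\;\gamma|\eta|.$$
Multiply (5.6) by $\lambda j^{-2}$ and sum over $j$. Use $\sum_{j\ge2}j^{-4}<\frac1{12}$, and use (5.4) for the terms containing $f$. The right side of (5.5) is then at most $\int\Pi+C\int|f|$, where
$$\Pi=\frac1{192}\Big(\sqrt{8\kappa}\,|\eta|+\tfrac43\kappa\gamma\Big)^2+\sqrt{\kappa/12}\;\gamma|\eta|.$$
Where $\kappa\le4$,
$$\Pi\le\tfrac16|\eta|^2+\tfrac4{27}\gamma^2+\Big(\tfrac{2\sqrt2}9+\tfrac1{\sqrt3}\Big)\gamma|\eta|\le0.44|\eta|^2+0.9\gamma^2.\tag{5.7}$$
Here we used $\frac{2\sqrt2}9+\frac1{\sqrt3}<0.9$ and $0.9\gamma|\eta|\le0.27|\eta|^2+0.75\gamma^2$. Where $\kappa>4$, we have $\Pi\le C$ by (5.4).

*Step 3: the set $\{\kappa>4\}$ is small.* This set is empty if $n\le16$. In general, sum over all $n$ components and put
$$S=\sum_i(1+v_i),\quad N=\sum_i(1-v_i^2),\quad P=\sum_iv_i(1-v_i^2),\quad R=2P+\lambda gN.$$
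By (5.2), $-\Delta S=R-\sum_if_i$. We also have
$$|P|\le N\le2S,\qquad\lambda g\le\tfrac13,\qquad g=\tfrac43-\tfrac23S-\tfrac13P.$$
We claim that $R\le-N/6$ wherever $\lambda S\ge\frac{15}4$. There are three cases.

- If $P\ge0$, then $\lambda g\le\frac13-\frac52=-\frac{13}6$. So $R\le2N-\frac{13}6N$.
- If $P\le-N/4$, then $R\le-\frac12N+\frac13N$.
- If $-N/4<P<0$, then $P>-S/2$. So $\lambda g\le\frac13-\frac12\lambda S<-1$, and $R\le-N$.

Test the equation for $S$ with $\psi=(\lambda S-\frac{15}4)_+$. Since $\int\nabla\psi\cdot\nabla S\ge0$, we get $\int\psi N\le C\int|f|$. We have $\kappa\le\lambda S$ and $\kappa\le\lambda N$. So on $\{\kappa>4\}$ we have $\psi\ge\frac14$ and $N\ge16$. Therefore
$$\int\mathbf 1_{\{\kappa>4\}}\le C\int|f|.\tag{5.8}$$

*Step 4: conclusion.* Combining (5.3), (5.5), (5.7) and (5.8) gives
$$2\int\xi\,dx+\frac1{20}\int(|\eta|^2+\gamma^2)\le C\int|f|.$$
Finally,
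$$\varepsilon h=\sum_iq_i^2|\eta_i|+\gamma^2\le\sqrt{2V}\,\sqrt{|\eta|^2+\gamma^2}.$$
Hence $(\int h\,dx)^2\le2E_0\int(|\eta|^2+\gamma^2)$. The proposition follows from (5.2). ∎

## 6. Proof of Theorem 1

### 6.1 Convergence to a Brakke flow

Let $Z_0$ be the set of points of $\{\pm1\}^n$ with exactly one entry $+1$. It suffices to prove each assertion along a further subsequence, so assume $\lambda_k\to\lambda_\infty$. We check admissibility.

If $\lambda_\infty>0$, take $Z=Z_0$. These points are the common zeros of the $V_k$, and the Hessians there are at least $4I$. So (A1)–(A3) hold.

If $\lambda_\infty=0$, take $Z=\{\pm1\}^n$. Condition (A1) is clear, and (A3) follows from $\lambda_k/\varepsilon_k\to\infty$. For $v\in\mathcal K$ near $p\in Z$,
$$(v_i-p_i)\,\partial_iV=(1-|v_i|)(1-v_i^2)\,(2|v_i|+p_i\lambda g).$$
This gives (A2) for large $k$.

So Theorem 2 applies. Integrate Proposition 8 over $(2\varepsilon_k^2,t_*)$. The right side tends to zero. The omitted time interval contributes $O(\varepsilon_k^2)$, because $|\xi|\le e$ and $h\le2e$. By Theorem 2(2),
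$$2\int_0^{t_*}\!\!\int\operatorname{tr}Q\,d\omega+\frac1{40E_0}\limsup_k\int_0^{t_*}\Big(\int h_k\,dx\Big)^2dt\le0.$$
Both terms are nonnegative, so both vanish. This proves part 3 of Theorem 1. By Theorem 2(5), $\mu_t=\frac38\omega_t$ is a rectifiable Brakke flow.

The inequality $\sum_i|\nabla\Phi(v_i)|\le e$ gives $\frac43\sum_i|\nabla\chi_i|\le\omega_t$ in the limit. Together with Theorem 2(4), this proves part 2.

### 6.2 Integrality

It remains to show that $\theta_t\in\frac83\mathbb N$. We count layers on a normal line, as in [HT, T]. The line is selected by Allard's strong constancy argument [A], which has been used for scalar phase transitions in [DP].

Fix $t>0$ with $\liminf_k\mathcal D_k(t)<\infty$, and take a subsequence as in Proposition 6. Propositions 6 and 8 give, at this time,
$$M_k\rightharpoonup\nu\otimes\nu\,\omega_t,\qquad\int h_k\,dx\to0.$$

*Step 1: blow-up.* At $\omega_t$-a.e. $x_0$, the measure $\omega_t$ has a tangent plane with multiplicity $\theta>0$, the point $x_0$ is a Lebesgue point of $\nu\otimes\nu$, and $\bar J(B_r(x_0))=O(r^{d-1})$. Fix such a point. Choose coordinates $x=(x',x_d)$ in which the tangent plane is $\{x_d=0\}$, and write $\nabla'$ for the gradient in $x'$. Fix $\tau\in(0,\delta_0]$.

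Replace $v_k$ by $v_k(x_0+r_k\,\cdot\,,t)$ and $\varepsilon_k$ by $\varepsilon_k/r_k$, where $r_k\to0$ sufficiently slowly. Then still $\varepsilon_k\to0$, the spatial bounds (2.2) persist, and
$$e_k\rightharpoonup\theta\,\mathcal H^{d-1}\llcorner\{x_d=0\}.$$
On the cylinder $\mathcal C=B_2^{d-1}\times(-2,2)$ we also have
$$o_k:=h_k+\varepsilon_k|\nabla'v_k|^2+|\operatorname{div}T_k|+\operatorname{dist}(v_k,Z_0)+e_k\mathbf 1_{\{|x_d|\ge1/2\}}\to0\quad\text{in }L^1(\mathcal C).$$
By Lemma 3, applied before rescaling, we can also arrange that
$$\int_{\mathcal C\cap\{z<\tau\}}\tilde e_k\le C\theta\tau.$$

*Step 2: choice of a line.* Take $\zeta\in C_c^\infty((-2,2);[0,1])$ with $\zeta=1$ on $[-1,1]$, and put $\Theta_k(x')=\int\zeta(x_d)\,e_k\,dx_d$. Then $\Theta_k\rightharpoonup\theta$.

Integrate the first $d-1$ components of $\operatorname{div}T_k$ against $\zeta\,dx_d$. This gives $\nabla\Theta_k=\operatorname{div}R_k+b_k$, where $R_k=\int\zeta\,\varepsilon_k\nabla'v_k^{\mathsf T}\nabla'v_k\,dx_d\to0$ in $L^1(B_2^{d-1})$ and $b_k$ is bounded in $L^1$. Let $\varphi\in C_c^\infty(B_2^{d-1})$ equal $1$ on $B_1^{d-1}$. Then
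$$\varphi\Theta_k=\Delta^{-1}\operatorname{div}\operatorname{div}(\varphi R_k)+\Delta^{-1}\operatorname{div}\tilde b_k,$$
where $\tilde b_k$ is bounded in $L^1$ and has fixed compact support.

The first term tends to zero in distributions. It also tends to zero in measure, by the Calderón–Zygmund weak $(1,1)$ estimate. The second term is precompact in $L^1_{\rm loc}$, since it is a convolution with a fixed locally integrable kernel. Hence $\Theta_k\to\theta$ in measure on $B_1^{d-1}$.

By Chebyshev's inequality there are points $x_k'$ such that, on the line $\{x_k'\}\times(-2,2)$,
$$\Theta_k(x_k')\to\theta,\qquad\int o_k\,dx_d\to0,\qquad\int_{\{z<\tau\}}\tilde e_k\,dx_d\le C\theta\tau.\tag{6.1}$$
Write $w=v_k(x_k',\cdot)$. Choose a closed interval $I_k$ with $[-\frac12,\frac12]\subset I_k\subset[-1,1]$ such that $\operatorname{dist}(w,Z_0)\to0$ at its endpoints.

For $b,b'\ge0$ we have $(b-b')^2\le|b^2-b'^2|$. Hence $0\le e_k-\sum_i|(\Phi\circ w_i)'|\le o_k$ on the line. By (6.1),
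$$\sum_i\int_{I_k}|(\Phi\circ w_i)'|\to\theta.\tag{6.2}$$

*Step 3: counting layers.* Fix $\delta\in(0,\frac12)$. For large $k$, $w_i$ has no critical point in $I_k\cap\{|w_i|\le1-\delta\}$. Indeed, by (2.2), around such a point there would be an interval of length $c\delta\varepsilon_k$ on which $1-w_i^2\ge\delta/2$ and $\varepsilon_k|w_i'|\le\delta/4$. This would give $\int o_k\,dx_d\ge c\delta^3$, contradicting (6.1).

So $I_k\cap\{|w_i|\le1-\delta\}$ consists of finitely many intervals, say $N_{i,k}$. Each is mapped monotonically onto $[\delta-1,1-\delta]$, and each contributes
$$\sigma_\delta=\Phi(1-\delta)-\Phi(\delta-1)$$
to (6.2). The number $N_{i,k}$ is odd exactly when $w_i$ has different signs at the endpoints of $I_k$. Two points of $Z_0$ differ in zero or two coordinates. Hence $\sum_iN_{i,k}$ is even.

It remains to bound the contribution of $\{|w_i|>1-\delta\}$ to (6.2).

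- On $\{z<\tau\}$ we have $|(\Phi\circ w_i)'|\le2z|w_i'|\le\tilde e_k$. By (6.1), this part contributes at most $C\theta\tau$.
- By (A1), the set $I_k\cap\{z\ge\tau\}$ has length at most $C\theta\varepsilon_k/\tau^2$. Where $|w_i|>1-\delta$ we have $|(\Phi\circ w_i)'|\le C\delta/\varepsilon_k$. So this part contributes at most $C\theta\delta/\tau^2$.

Therefore
$$\operatorname{dist}(\theta,\,2\sigma_\delta\mathbb Z)\le C\theta\,(\tau+\delta\tau^{-2}).$$
Let $\delta\to0$, so that $\sigma_\delta\to\frac43$, and then let $\tau\to0$. Since $\theta>0$, we get $\theta\in\frac83\mathbb N$. Thus $\mu_t$ is integral for a.e. $t$, and Theorem 1 is proved. ∎
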